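\documentclass{article}
\usepackage[letterpaper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\H{\mathbb{H}}
\def\K{\mathbb{K}}
\def\Im{\operatorname{Im}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Nonsingular Bilinear Maps Beyond Milgram's}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A real bilinear map $\varPhi:\R^r\times\R^s\to\R^N$ is called nonsingular when $\varPhi(x,y)\neq0$ for all nonzero $x$ and $y$. We write $r\#s$ for the least $N$ that admits such a map. The model examples are the products in $\R$, $\C$, the quaternions $\H$ and the octonions $\K$. Lower bounds for $r\#s$ go back to Hopf \cite{Hopf} and Stiefel \cite{Stiefel}. Upper bounds have geometric content: a nonsingular map with $r=s=n<N$ gives an immersion of $\R P^{n-1}$ in $\R^{N-1}$ \cite{Ginsburg}. Chapter 12 of \cite{Shapiro} surveys the subject.

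Multiplying polynomials of degrees $p$ and $q$ over a division algebra of dimension $\delta$ gives a nonsingular map
\begin{equation}\label{poly}
\R^{\delta(p+1)}\times\R^{\delta(q+1)}\to\R^{\delta(p+q+1)}.
\end{equation}
In 1967 Milgram \cite{Milgram} showed that for $p=q$ the target can be reduced by $\alpha(p)$, the number of ones in the binary expansion of $p$. Lam \cite{Lam68} showed that, alternatively, one of the two factors can be enlarged by a similar count of digits. Further maps were obtained from octonion commutators by Lam \cite{Lam67}, Adem \cite{Adem68,Adem71}, and Dom\'inguez and Lam \cite{DL}. For large $n$, however, Milgram's saving has not been improved by more than a bounded amount. For almost all $n$ it gives $2n-n\#n\geq(\frac12-o(1))\log_2n$.

The purpose of this paper is to show that all three dimensions in (\ref{poly}) can be improved at once (Theorem \ref{main}). The construction is explicit and elementary. It doubles Milgram's saving for almost all $n$. It also contains a nonsingular map
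$$\R^{25}\times\R^{25}\to\R^{39},$$
which shows that the immersion dimension of $\R P^{24}$ is $38$. To our knowledge this was the smallest undecided case of the immersion problem for real projective spaces. More generally, we determine the immersion dimensions of $\R P^{2^i+8}$ for $i\geq4$ and of $\R P^{2^i+16}$ for $i\geq5$. Finally, Dom\'inguez and Lam asked for a nonsingular map $\K^8\times\K^8\to\K^{15}$ with a commutator component. We construct such a map $\K^m\times\K^m\to\K^{2m-1}$ for every $m\geq2$.

\section{Vector products and the octonions $\K$}\label{secvp}

Let $F=\R(X)$ be the field of real rational functions, and give $F^d$ the bilinear form $\ip xy=\sum x_iy_i$.

\begin{defi}
A \emph{vector product} on $F^d$ is an $F$-bilinear map $F^d\times F^d\to F^d$, written $x\times y$, such that
\begin{enumerate}
\item the trilinear form $\ip{x\times y}z$ is alternating, and
\item $x\times y\neq0$ whenever $x$ and $y$ are linearly independent over $F$.
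\end{enumerate}
\end{defi}

No condition is placed on the length of $x\times y$.

Let $\Lambda$ be $\R$, $\C$, $\H$ or $\K$, of dimension $\delta$, and let $\Im\Lambda=\R^{\delta-1}$ be its imaginary part. For $a,b\in\Im\Lambda$ put $a\times b=\frac12(ab-ba)$. We need only two standard facts:
\begin{enumerate}
\item $\ip{a\times b}c$ is alternating;
\item $\ip{a\times b}{a\times b}=\sum_{i<j}(a_ib_j-a_jb_i)^2$.
\end{enumerate}
These are polynomial identities, so they remain true for vectors with entries in $F$. A sum of squares in $F$ vanishes only if each term does. Hence the commutator of $\Lambda$ gives a vector product on $F^{\delta-1}$.

\begin{remark}
Over $\R$ itself, vector products exist only for $d=0,1,3,7$; see \cite[Theorem 2]{DS}. Over $F$ the sequence continues, as we show next.
\end{remark}

\section{Twisted doubling of a vector product}\label{secdouble}

Put $Y=X^2$ and $E=\R(Y)\subset F$. Every scalar or vector $\xi$ over $F$ is uniquely of the form $\xi=\xi'+X\xi''$ with $\xi',\xi''$ defined over $E$. For $\xi,\eta\in F^d$ set
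$$\widetilde\xi=\xi'-X\xi'',\qquad S\xi=\xi''+X\xi',\qquad
\sigma(\xi,\eta)=\ip{\xi'}{\eta''}-\ip{\xi''}{\eta'}.$$
Then $S$ is an $E$-linear involution, $\sigma$ is an alternating $E$-bilinear form, and $X\sigma(\xi,\eta)$ is the odd part of $\ip{\widetilde\xi}{\eta}$. Moreover,
\begin{equation}\label{pos}
\sigma(\eta,X\eta)=\ip{\eta'}{\eta'}-Y\ip{\eta''}{\eta''}\neq0\qquad\text{for }\eta\neq0,
\end{equation}
because this function is positive at all but finitely many negative values of $Y$.

We identify $E\oplus F^d$ with $E^{2d+1}$ by $(\lambda,\xi)\mapsto(\lambda,\xi',\xi'')$.

\begin{defi}
The \emph{double} of a vector product on $F^d$ is the $E$-bilinear product on $E^{2d+1}$ given by
\begin{equation}\label{double}
(\lambda,\xi)\times(\mu,\eta)=\Bigl(\sigma(\xi,\eta),\ S\bigl(\xi\times\eta+\lambda\widetilde\eta-\mu\widetilde\xi\,\bigr)\Bigr).
\end{equation}
\end{defi}

The formula imitates the classical description of $\Im\K$ as $\R\oplus\C^3$, with $F/E$ in the role of $\C/\R$.

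\begin{theorem}\label{thmdouble}
The double of a vector product is a vector product.
\end{theorem}

\begin{proof}
Let $x=(\lambda,\xi)$, $y=(\mu,\eta)$ and $z=(\nu,\zeta)$. For $\theta\in F^d$, the inner product of $S\theta$ and $\zeta$ as vectors of $E^{2d}$ is
$$\ip{\theta''}{\zeta'}+\ip{\theta'}{\zeta''}=\ip\theta\zeta''.$$
Therefore, in $E^{2d+1}$,
\begin{equation}\label{form}
\ip{x\times y}z=\nu\,\sigma(\xi,\eta)+\lambda\,\sigma(\eta,\zeta)+\mu\,\sigma(\zeta,\xi)+\ip{\xi\times\eta}{\zeta}''.
\end{equation}
This expression is invariant under cyclic permutation of $x,y,z$ and vanishes when $x=y$. So it is alternating.

Suppose now that $x$ and $y$ are independent over $E$ and that $x\times y=0$. The product then vanishes on every basis of the plane they span. We may thus assume that $\mu=0$, and hence that $\eta\neq0$.

Take $z=(0,X\eta)$ in (\ref{form}). The last term vanishes, since $\ip{\xi\times\eta}{X\eta}=X\ip{\xi\times\eta}\eta=0$. What remains is $\lambda\,\sigma(\eta,X\eta)=0$, so $\lambda=0$ by (\ref{pos}).

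Formula (\ref{double}) now gives $\xi\times\eta=0$ and $\sigma(\xi,\eta)=0$. By the first equation, $\xi=f\eta$ for some $f=f'+Xf''\in F$. The second becomes $-f''\sigma(\eta,X\eta)=0$, so $f''=0$. Then $x=f'y$ with $f'\in E$, a contradiction.
\end{proof}

After renaming $Y$ as $X$, we may double again, as often as we wish.

\section{Polynomial frames and their dimensions}\label{secframes}

To obtain real bilinear maps we restrict a vector product to finite dimensional spaces of polynomials. The degree of a vector is the largest degree of its entries, and $\deg0=-\infty$.

\begin{defi}\label{frame}
Let $p,q,e$ be nonnegative integers with $p+q\leq e\leq p+q+1$. A \emph{frame of type $(p,q,e)$} for a vector product on $F^d$ is a triple of finite dimensional real subspaces $P,Q,Z\subset\R[X]^d$ such that
\begin{enumerate}
\item the elements of $P$ have degree $\leq p$, and those of $Q$ have degree $\leq q$;
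\item $Z$ contains every polynomial vector of degree $<e$;
\item $\xi\times\eta\in Z$ for all $\xi\in P$ and $\eta\in Q$.
\end{enumerate}
\end{defi}

Given such a frame, define real subspaces of $\R[Y]^{2d+1}$ by
\begin{align*}
P_1&=\{(\lambda,\xi):\ \xi\in P,\ \ 2\deg_Y\lambda<e-q\},\\
Q_1&=\{(\mu,\eta):\ \eta\in Q,\ \ 2\deg_Y\mu<e-p\},\\
Z_1&=\{(\nu,S\zeta):\ \zeta\in Z,\ \ 2\deg_Y\nu<p+q\},
\end{align*}
where $\lambda,\mu,\nu\in\R[Y]$. Put $p_1=\lfloor p/2\rfloor$, $q_1=\lfloor q/2\rfloor$ and $e_1=\lfloor e/2\rfloor$.

\begin{proposition}\label{step}
$(P_1,Q_1,Z_1)$ is a frame of type $(p_1,q_1,e_1)$ for the doubled product. Its dimensions exceed those of $(P,Q,Z)$ by
$$\Bigl\lceil\frac{e-q}2\Bigr\rceil,\qquad\Bigl\lceil\frac{e-p}2\Bigr\rceil,\qquad\Bigl\lceil\frac{p+q}2\Bigr\rceil$$
respectively.
\end{proposition}

\begin{proof}
The dimensions are read off from the definitions. From $2p_1+2q_1\leq e\leq2p_1+2q_1+3$ we get $p_1+q_1\leq e_1\leq p_1+q_1+1$. We check the three conditions in turn.

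(1) For $(\lambda,\xi)\in P_1$, the vectors $\xi'$ and $\xi''$ have $Y$-degree at most $p_1$. So does $\lambda$, since $2\deg_Y\lambda\leq e-q-1\leq p$. The same argument applies to $Q_1$.

(2) Let $(\nu,S\zeta)$ be a polynomial vector of $Y$-degree $<e_1$. Then $2\deg_Y\nu\leq e-2<p+q$, and
\begin{equation}\label{low}
\deg_X\zeta\leq2e_1-1<e.
\end{equation}
Hence $\zeta\in Z$, and the vector lies in $Z_1$.

(3) Let $(\lambda,\xi)\in P_1$ and $(\mu,\eta)\in Q_1$. The vectors $\lambda\widetilde\eta$ and $\mu\widetilde\xi$ have $X$-degree $<e$, so $\xi\times\eta+\lambda\widetilde\eta-\mu\widetilde\xi$ lies in $Z$. Also, $X\sigma(\xi,\eta)$ is the odd part of a polynomial of degree $\leq p+q$, so $2\deg_Y\sigma(\xi,\eta)<p+q$.
\end{proof}

Each doubling thus removes the last binary digit of $p$, $q$ and $e$. To keep count, we put
\begin{align*}
\beta(q,e)&=\text{the number of binary places where $q$ has a $1$ and $e$ has a $0$},\\
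\gamma(p,q)&=\text{the number of binary places where $p$ and $q$ both have a $1$}.
\end{align*}

\begin{theorem}\label{thmframe}
A frame $(P,Q,Z)$ of type $(p,q,e)$ gives a nonsingular bilinear map $\varPhi:\R^r\times\R^s\to\R^N$ with
\begin{align*}
r&=\dim P+e-q+\beta(q,e),\\
s&=\dim Q+e-p+\beta(p,e),\\
N&=\dim Z+p+q+1-\gamma(p,q).
\end{align*}
\end{theorem}

\begin{proof}
Choose $k$ with $2^k>e$, and apply Theorem \ref{thmdouble} and Proposition \ref{step} $k$ times. We reach a vector product with a frame $(P_k,Q_k,Z_k)$ of type $(0,0,0)$. The elements of $P_k$ and $Q_k$ are constant vectors, so we may define
$$\varPhi:P_k\times Q_k\to\R\oplus Z_k,\qquad\varPhi(x,y)=\bigl(\ip xy,\ x\times y\bigr).$$
Suppose $\varPhi(x,y)=0$. Then $x$ and $y$ are dependent over the function field. Being constant, they are dependent over $\R$. They are also orthogonal, so one of them is zero.

For the dimensions, let $[\,\cdot\,]$ be $1$ or $0$ according as the enclosed statement is true or false. Checking the four parities in each case gives
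\begin{align*}
\Bigl\lceil\frac{e-q}2\Bigr\rceil&=(e-q)-(e_1-q_1)+[\,q\text{ odd and }e\text{ even}\,],\\
\Bigl\lceil\frac{p+q}2\Bigr\rceil&=(p+q)-(p_1+q_1)-[\,p\text{ odd and }q\text{ odd}\,].
\end{align*}
Summed over the $k$ steps, these telescope to
$$\dim P_k-\dim P=e-q+\beta(q,e),\qquad\dim Z_k-\dim Z=p+q-\gamma(p,q).$$
The count for $Q_k$ is symmetric to that for $P_k$.
\end{proof}

\begin{example}\label{exquat}
Starting from type $(2,2,5)$, the successive types are $(1,1,2)$, $(0,0,1)$ and $(0,0,0)$. The dimensions increase by $(2,2,2)$, then $(1,1,1)$, then $(1,1,0)$. So the zero space $F^0$ already produces a nonsingular map $\R^4\times\R^4\to\R^4$.
\end{example}

\section{The nonsingular bilinear maps $\varPhi$ and octonion commutators}\label{secmain}

\begin{theorem}\label{main}
Let $\delta\in\{1,2,4,8\}$, let $p,q\geq0$, and put $e=p+q+1$. There is a nonsingular bilinear map
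$$\varPhi:\R^{\delta(p+1)+\beta(q,e)}\times\R^{\delta(q+1)+\beta(p,e)}\longrightarrow\R^{\delta e-\gamma(p,q)}.$$
\end{theorem}

\begin{proof}
Use the vector product on $F^{\delta-1}$ from Section \ref{secvp}. Let $P$, $Q$ and $Z$ consist of all polynomial vectors of degree at most $p$, $q$ and $p+q$ respectively. They form a frame of type $(p,q,e)$, with dimensions $(\delta-1)(p+1)$, $(\delta-1)(q+1)$ and $(\delta-1)e$. Apply Theorem \ref{thmframe}.
\end{proof}

Let $\rho(p)$ be the number of occurrences of the string $10$ in the binary expansion of $p$. Then $\beta(p,2p+1)=\rho(p)$ and $\gamma(p,p)=\alpha(p)$, so the case $p=q$ reads
\begin{equation}\label{square}
n\#n\leq\delta(2p+1)-\alpha(p)\qquad\text{for }n=\delta(p+1)+\rho(p).
\end{equation}
The target is that of Milgram's map, but each factor has $\rho(p)$ more dimensions. In Theorem \ref{main}, keeping only one of the two terms $\beta$ and dropping $\gamma$ gives the dimensions of Lam's maps \cite{Lam68}.

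\begin{example}\label{ex25}
For $\delta=8$ and $p=q=2$, the three doublings of Example \ref{exquat} give a nonsingular map $\R^{25}\times\R^{25}\to\R^{39}$. We write it out. Let
$$x=(a_0,a_1,a_2,\lambda_1,\dots,\lambda_4),\qquad y=(b_0,b_1,b_2,\mu_1,\dots,\mu_4)$$
lie in $(\Im\K)^3\oplus\R^4$. Put $c_k=\sum_{i+j=k}a_i\times b_j$, and abbreviate $B(x,y)-B(y,x)$ to $\{B\}$. There are five components in $\Im\K$, shown on the left, and four real components, shown on the right:
$$\begin{array}{ll}
c_0+\{\lambda_1b_0+\lambda_3b_1\}, & \qquad\{\ip{a_0}{b_1}+\lambda_3\mu_1+\lambda_4\mu_2\},\\[2pt]
c_1+\{-\lambda_1b_1+\lambda_3b_0+\lambda_4b_2\}, & \qquad\{\ip{a_2}{b_1}-\lambda_3\mu_2+\lambda_4\mu_1\},\\[2pt]
c_2+\{\lambda_1b_2+\lambda_2b_0+\lambda_4b_1\}, & \qquad\{\ip{a_0}{b_2}+\lambda_1\mu_2+\lambda_4\mu_3\},\\[2pt]
c_3+\{-\lambda_2b_1-\lambda_3b_2+\lambda_4b_0\}, & \qquad\ip xy,\\[2pt]
c_4+\{\lambda_2b_2\}. &
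\end{array}$$
\end{example}

Frames with $e=p+q$ give a second family, in which one commutator survives all the doublings unchanged.

\begin{theorem}\label{thmcomm}
\emph{(a)} Let $U_1,U_2,U_3\subset\Im\K$ be subspaces of dimensions $u_1,u_2,u_3$ such that $a\times b\in U_3$ for all $a\in U_1$ and $b\in U_2$. For all $p,q\geq0$ there is a nonsingular bilinear map
$$\R^{8p+u_1+\beta(q,p+q)}\times\R^{8q+u_2+\beta(p,p+q)}\longrightarrow\R^{8(p+q)+1+u_3-\gamma(p,q)}.$$

\emph{(b)} For every $m\geq2$ there is a nonsingular bilinear map $\K^m\times\K^m\to\K^{2m-1}$ whose first component at $\bigl((a_0,\dots,a_{m-1}),(b_0,\dots,b_{m-1})\bigr)$ is $a_0b_0-b_0a_0$. Its image lies in a real subspace of codimension $\alpha(m-1)$.
\end{theorem}

\begin{proof}
(a) Let $P$, $Q$ and $Z$ consist of the polynomials over $\Im\K$ of degree at most $p$, $q$ and $p+q$ whose coefficients of $X^p$, $X^q$ and $X^{p+q}$ lie in $U_1$, $U_2$ and $U_3$ respectively. This is a frame of type $(p,q,p+q)$, with dimensions $7p+u_1$, $7q+u_2$ and $7(p+q)+u_3$. Apply Theorem \ref{thmframe}.

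(b) Take $p=q=m-1$ and $U_1=U_2=U_3=\Im\K$ in (a), so that $e=2p$. Let $\ell:Z\to\Im\K$ be the coefficient of $X^e$. It is onto, and it kills every vector of degree $<e$. Define $\ell_1:Z_1\to\Im\K$ by $\ell_1(\nu,S\zeta)=\ell(\zeta)$. Then $\ell_1$ is onto, and by (\ref{low}) it kills every vector of degree $<e_1$. Since $\lambda\widetilde\eta$ and $\mu\widetilde\xi$ have degree $<e$, we also have
$$\ell_1\bigl((\lambda,\xi)\times(\mu,\eta)\bigr)=\ell(\xi\times\eta)\qquad\text{on }P_1\times Q_1.$$
By induction there is a surjection $\ell_k:Z_k\to\Im\K$ with $\ell_k(x\times y)=\pi x\times\pi y$. Here $\pi:P_k\to P\to\Im\K$ forgets the adjoined coordinates and then takes the coefficient of $X^p$.

As $p\geq1$, we have $\beta(p,2p)\geq1$, so $\dim P_k\geq8m$. Choose a subspace of $P_k=Q_k$ of dimension $8m$ on which $\pi$ is onto. Identify it with $\K^m$ in such a way that $\pi$ becomes $\Im a_0$. Then $2\ell_k(x\times y)=a_0b_0-b_0a_0$. The remaining components of $\varPhi$ take up $16p+1-\alpha(p)\leq8(2m-2)$ real dimensions, so they fit into $\K^{2m-2}$. The total is $8(2m-1)-\alpha(p)$.
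\end{proof}

The case $m=8$ of (b) answers the question of Dom\'inguez and Lam.

For (a) one can use the subspaces familiar from \cite{Lam67,Adem68}. With orthogonal complements taken in $\Im\K$, and $W=\langle i,j,k\rangle^\perp$, the pairs $(U_1,U_2)$ are
$$(\Im\K,\Im\K),\quad(\Im\K,\langle i\rangle),\quad(k^\perp,\langle i,j\rangle),\quad(W,W),$$
$$(\langle i,j\rangle,\langle i,j\rangle),\quad(\langle i\rangle,\langle i\rangle\oplus W),\quad(\langle i\rangle,\langle i\rangle),\quad(0,\Im\K).$$
Their products span subspaces of dimensions $7,6,5,3,1,4,0,0$. For $p=q=3$ we obtain the following types $(r,s,N)$. Each has a target one dimension smaller than the corresponding map in the table of \cite{DL}.
\begin{equation}
\begin{tabular}{|c|c|c|c|c|c|c|c|c|}
\hline
$r$&32&32&31&29&27&26&26&25\\\hline
$s$&32&26&27&29&27&30&26&32\\\hline
$N$&54&53&52&50&48&51&47&47\\\hline
\end{tabular}
\end{equation}
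The first column is Milgram's type, now realized with a commutator component.

\section{Optimal maps and immersions of projective spaces}

By (\ref{square}) and \cite{Ginsburg}, the space $\R P^{8p+7+\rho(p)}$ immerses in $\R^{16p+7-\alpha(p)}$ for every $p\geq1$. Two infinite families of these immersions are best possible. For the lower bounds we quote the following results.
\begin{itemize}
\item[(AG)] If $n=2^a+2^b+1$ with $a>b\geq2$, then $\R P^n$ does not immerse in $\R^{2n-5}$ (Adem and Gitler \cite{AG}).
\item[(KW)] If $m\equiv6\pmod 8$ and $\alpha(m)=3$, then $\R P^{2m+4}$ does not immerse in $\R^{4m-4}$ (Kitchloo and Wilson \cite{KW}).
\end{itemize}

\begin{proposition}\label{imm}
\emph{(a)} For $i\geq4$, the least Euclidean space in which $\R P^{2^i+8}$ immerses has dimension $2^{i+1}+6$, and $(2^i+9)\#(2^i+9)=2^{i+1}+7$.

\emph{(b)} For $i\geq5$, the least Euclidean space in which $\R P^{2^i+16}$ immerses has dimension $2^{i+1}+21$, and $(2^i+17)\#(2^i+17)=2^{i+1}+22$.
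\end{proposition}

\begin{proof}
The maps, and hence the immersions, come from (\ref{square}) with $\delta=8$. For (a) take $p=2^{i-3}$, so that $\rho(p)=\alpha(p)=1$. For (b) take $p=2^{i-3}+1$, so that $\rho(p)=1$ and $\alpha(p)=2$.

By (AG), the subspace $\R P^{2^i+5}$ of $\R P^{2^i+8}$ does not immerse in $\R^{2^{i+1}+5}$. By (KW) with $m=2^{i-1}+6$, the space $\R P^{2^i+16}$ does not immerse in $\R^{2^{i+1}+20}$. So the immersions are optimal, and therefore so are the maps.
\end{proof}

In particular, $\R P^{24}$, $\R P^{40}$ and $\R P^{48}$ have immersion dimensions $38$, $70$ and $85$. The values for $\R P^n$ with $n\leq23$ are classical; see the table in \cite{FTY}. For $\R P^{24}$ an immersion in $\R^{39}$ was known \cite{Randall}.

Many of the maps with $p\neq q$ are optimal as well.

\begin{proposition}
If $\gamma(p,q)=0$, the target in Theorem \ref{main} has the least possible dimension. For example, $17\#25=32$ and $26\#49=64$.
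\end{proposition}

\begin{proof}
By \cite{Hopf,Stiefel}, a nonsingular map $\R^r\times\R^s\to\R^N$ forces $\binom Nj$ to be even whenever $N-s<j<r$. Take $r,s$ as in Theorem \ref{main} and $N=\delta e-1$. Then $j=\delta(p+1)-1$ lies in this range. By Lucas' theorem, $\binom Nj\equiv\binom{p+q}p\equiv1\pmod2$, so no such map exists. The examples are $\delta=8$ with $(p,q)=(1,2)$ and $(2,5)$.
\end{proof}

Lastly we measure the saving for typical dimensions.

\begin{proposition}\label{typical}
Fix $\varepsilon>0$ and let $L\to\infty$. For all but $o(2^L)$ of the positive integers $n\leq2^L$, and for all but $o(4^L)$ of the pairs of positive integers $r,s\leq2^L$,
$$n\#n\leq2n-(1-\varepsilon)L,\qquad r\#s\leq r+s-\bigl(\tfrac34-\varepsilon\bigr)L.$$
\end{proposition}

\begin{proof}
We may assume $\varepsilon<1$. Put $c=\lceil(1-\varepsilon)L/4\rceil$, and use $\delta=1$ throughout.

For $p$ uniform in $[0,2^L)$, the law of large numbers shows that $\rho(p)\geq c$ and $\alpha(p)\geq2c$ with probability tending to $1$. Hence, for almost all $n$, the number $p=n-1-c$ is nonnegative and has both properties. Restricting the map (\ref{square}) then gives $n\#n\leq2p+1-2c=2n-1-4c$.

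If $p$ and $q$ are independent and uniform in $[0,2^L)$, then any two of $p$, $q$ and $e=p+q+1$ are independent and uniform modulo $2^L$. So each of $\beta(q,e)$, $\beta(p,e)$ and $\gamma(p,q)$ is binomially distributed with mean $L/4$. All three are at least $c$ with probability tending to $1$. Taking $p=r-1-c$ and $q=s-1-c$ in Theorem \ref{main} gives $r\#s\leq r+s-1-3c$ for almost all pairs.
\end{proof}

The constant $1$ in the first inequality replaces Milgram's $\frac12$. It cannot be raised beyond $3$, by Davis's theorem \cite{Davis} that $\R P^{2(m+\alpha(m)-1)}$ does not immerse in $\R^{4m-2\alpha(m)}$. We do not close this gap.

Nor does (\ref{square}) improve on Milgram's map when $p+1$ is a power of $2$, since then $\rho(p)=0$. A natural test for a further construction is a nonsingular map
$$\R^{64}\times\R^{64}\to\R^{116}.$$
Theorem \ref{main} reaches $\R^{117}$, and James's nonimmersion theorem \cite{James} excludes $\R^{115}$.

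\end{document}
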